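# A three-dimensional short-range spin glass without a ferromagnetic spin glass phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give each spin of the ferromagnetically biased Edwards–Anderson model on the cubic lattice $q$ additional internal states. For every large fixed $q$ we prove that there is no mixed phase at zero temperature. Below a single critical bias, the magnetization vanishes and antiperiodic boundary conditions change the energy by $O(L)$. Above it, the system is magnetized, the same twist costs an energy of order $L^2$, and no sponge excitation has bounded energy. The proof does not assume weak disorder. Its main ingredient is a surface tension for the glass, obtained from the entropy of the ground state over samples.

Can spin glass order survive inside a ferromagnet in three dimensions? Krzakala and Martin [1] computed ground states for sizes $L\le12$. They found that sponge excitations and fragility under a change of boundary conditions disappear, within their resolution, where the magnetization appears. Monte Carlo work with $L\le20$ [2] found no sign of a mixed phase either. Such studies cannot exclude a narrow window of coexistence. To our knowledge, no proof excludes one in a three-dimensional short-range spin glass.

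Here we give such a proof, at every bias other than the critical value itself. We use a family of nearest-neighbor Gaussian models whose member $q=0$ is the first-neighbor model of [1]. The proof needs $q$ large, though independent of $L$. The case $q=0$ remains open.

***Theoretical expectations and earlier work —*** A mixed phase is predicted on the Bethe lattice [3], while droplet theory forbids it [4]. Mean-field models with multispin interactions can pass discontinuously from a glass to a ferromagnet [5]. A jump of this kind need not survive in finite dimension [6]. It could be replaced by a mosaic of magnetic and glassy domains, and in three dimensions both kinds of domain could percolate. We have to rule this out. Recent work on critical droplets [7] concerns unbiased couplings and is not used here.

The Ding–Zhuang argument [8] and its Pirogov–Sinai extension [9] treat weak disorder added to a pure model with a Peierls condition, and they need a symmetry between the phases. In our model the glass owes all its energy to the disorder, and no symmetry relates it to the ferromagnet.

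We borrow the coarse graining of Fisher, Fröhlich and Spencer [10], its application to optimized energies [8], the conditional expectations of Aizenman and Wehr [6], and Zahradník's induction on contour size [11]. A surface cost for amorphous states is a familiar heuristic of random first-order theory [12]. Lemmas 1–3 establish the version we need.

***The model —*** Let $T=(\mathbb Z/L\mathbb Z)^3$ and $N=L^3$. The state $\sigma_x=(\tau_x,s_x)$ consists of an orbital $\tau_x\in\{0,\dots,q\}$ and a sign $s_x=\pm1$. The spin is $\mathbf S_x=s_x\hat{\mathbf z}$ if $\tau_x=0$ (a *magnetic* site), and $\mathbf S_x=s_x\hat{\mathbf x}$ otherwise (a *transverse* site). Each bond $b=xy$ carries tables $\xi_b=(J_b,K_b)$ of independent standard Gaussians. For $0\le\rho<1$,

$$H=-(1-\rho)\sum_{b=xy}\big[J_b(\tau_x,\tau_y)\,\mathbf S_x\!\cdot\!\mathbf S_y+K_b(\tau_x,\tau_y)\big]-\rho\sum_{b=xy}S^z_xS^z_y. \tag{1}$$

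The transverse sector is a lattice random energy model [13].

Let $m^2=\mathbb E|N^{-1}\sum_x\mathbf S_x|^2$, averaged over the disorder and a uniformly chosen ground state. Let $\Delta E$ be the antiperiodic minus the periodic ground-state energy. Following [1], a configuration is a *sponge* if both the set where it differs from the ground state and the complement of that set contain winding clusters.

**Theorem.** *Let $\varepsilon_0>0$. For every sufficiently large $q$ there is $\rho_F\in(0,1)$, with $\rho_F/(1-\rho_F)$ of order $\sqrt{\log q}$, such that the following hold as $L\to\infty$.*

*(a) If $\rho<\rho_F$, then $m\to0$ and $\Delta E/L$ is bounded in probability.*

*(b) If $\rho>\rho_F$, then $\liminf m\ge1-\varepsilon_0$. There is $c_*>0$ such that, with probability tending to one:*

- *$\Delta E\ge c_*L^2$.*
- *For every ground state $\sigma$ and every configuration $\sigma'$, after a global spin reversal of $\sigma'$ if necessary, each connected set $D\subset\{x:\sigma'_x\ne\sigma_x\}$ with $|D|\ge(\log L)^6$ satisfies*

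$$H(\sigma')-H(\sigma)\ge c_*|D|^{2/3}. \tag{2}$$

*In particular, every sponge costs at least $c_*L^{2/3}$.*

Put $\mu=\rho/(1-\rho)$ and $W=-H/(1-\rho)$. Let $M=\max W$ and $e=\mathbb EM/N$. We write $u=\sqrt{\log q}$ and $\Lambda=\max(\mu,u)$. The letters $c,C$ denote universal positive constants. Two small constants $\varepsilon\le\min(\varepsilon_0/2,1/100)$ and $\delta$ are fixed first, and then $q$ is taken large.

For $R\subset T$, let $E(R)$ and $\partial R$ be the bonds with two ends and one end in $R$, so that $|E(R)|=3|R|-|\partial R|/2$. Let $W_R$ be the contribution of $E(R)$ to $W$. Sites at $\ell^\infty$ distance one are *$*$-adjacent*. A set *fits in $k$* if it lies in a cube of $k^3$ sites. Put $r=\lfloor L/4\rfloor$.

The *label* of $x$ is $\ell_x=S^z_x\in\{+,0,-\}$. For $0\le k\le r$, a configuration is *$(i,k)$-adapted to $R$* if the sites of $R$ with label different from $i$ are not $*$-adjacent to $R^c$, and their $*$-components fit in $k$.

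Let $\Omega_{ik}$ be the set of configurations $(i,k)$-adapted to $T$. Let $M_{ik}$ be the maximum of $W$ on it and $\sigma^{ik}$ a uniformly chosen maximizer. Set

$$e_{ik}=\mathbb EM_{ik}/N,\qquad a_{ik}=e-e_{ik}\ge0 .$$

Let $\mathcal C_x$ be the $*$-component of $x$ in $\{\ell\ne i\}$ for $\sigma^{ik}$, empty if $\ell_x=i$. We call $(i,k)$ *good* if $\mathbb E|\mathcal C_x|\le\varepsilon$. Every pair $(i,0)$ is good.

The following bounds hold, the last two for good pairs:

$$\max(3\mu,cu)\le e\le3\mu+Cu,\qquad e_{\pm k}\le3\mu+C\sqrt\varepsilon\,u,\qquad e_{0k}\le3\varepsilon\mu+Cu. \tag{3}$$

For the lower bounds, take all labels $+$, or maximize $K_b$ over transverse orbitals on each bond of a matching. For the upper bounds, the largest absolute entry of a table has $L^2$ norm at most $Cu$. For $e_{\pm k}$ we apply Cauchy–Schwarz to the event that a bond has an end with the wrong label, which has probability at most $2\varepsilon$.

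***Surface tension of the glass —*** We write $\mathrm{Ent}$ for Shannon entropy and $I$ for mutual information. The first lemma says that a choice which is far from determined by the disorder cannot be nearly optimal.

**Lemma 1.** *Let $F$ be a set of bonds. Let $f(y)=f_0(y)+\sum_{b\in F}K_b(y_b)$, where $f_0$ is deterministic and $y$ ranges over a fixed set of choices of one table position per bond. For any random $Y$, jointly distributed with $K$,*

$$\mathrm{Ent}(Y|K)\le Cu\,\mathbb E[\max f-f(Y)]+\tfrac1{10}|F|\log q .$$

*Proof.* Put $Q=(q+1)^2$ and $\beta=30\sqrt{2\log Q}$. Let $\pi\propto e^{\beta f}$, with marginals $\pi_b$. The Gibbs variational principle gives

$$\mathrm{Ent}(Y|K)\le\beta\,\mathbb E[\max f-f(Y)]+\sum_b\mathbb E\,\mathrm{Ent}(\pi_b).$$

Let $p_b=1-\sum_a\pi_b(a)^2$. Fano's inequality gives $\mathrm{Ent}(\pi_b)\le\log2+p_b\log Q$. By Gaussian integration by parts,

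$$\beta\,\mathbb Ep_b=\mathbb E\sum_aK_b(a)\pi_b(a)\le\sqrt{2\log Q}.$$

Thus $\mathbb Ep_b\le1/30$, which proves the claim for large $q$. ∎

Next we show that a glassy region of any shape gains a surface energy when it is optimized on its own.

**Lemma 2.** *Let $(0,k)$ be good, and suppose every site of $B$ has a neighbor in $B$. Then*

$$\mathbb E\max_{\Omega_{0k}}W_B\ge\tfrac13e_{0k}|E(B)|+cu|\partial B| .$$

*Proof.* The orbital field $\tau$ of $\sigma^{0k}$ is almost surely determined by $\xi$, since distinct orbital fields use different entries of $K$. Write $\mathrm{Ent}(\tau)=I(\tau;\xi)=hN$. The law of $\xi$ is invariant under permuting the transverse orbitals at any one site. Given the magnetic set, those orbitals are therefore independent and uniform, and $h\ge(1-\varepsilon)\log q$.

We now use the argument of Shearer's inequality [14]. Order the sites and the bonds. The chain rule and the independence of the tables give

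$$\mathrm{Ent}(\tau_B)\ge\sum_{x\in B}\mathrm{Ent}(\tau_x|\tau_{<x}),\qquad I(\tau;\xi_{E(B)})\le\sum_{b\in E(B)}I(\tau;\xi_b|\xi_{<b}).$$

Average over the images of $B$ under the symmetries of the torus, which are transitive on sites and on bonds. The left sides do not change. The right sides become $h|B|$ and $h|E(B)|/3$. Hence

$$\mathrm{Ent}(\tau_B|\xi_{E(B)})\ge h|\partial B|/6. \tag{4}$$

This uncertainty comes from the boundary. At each site of $B$ with a neighbor in $B^c$, choose an incident bond of $E(B)$. These bonds form a set $F$ with $|F|\le|\partial B|$. Let $Y$ record the orbitals at their ends.

Let $Y'$ record the signs at these boundary sites, together with the union $\mathcal C$ of the $\mathcal C_x$ over sites $x\in B$ that are $*$-adjacent to $B^c$. There are at most $e^{Cn}$ $*$-connected sets of size $n$ containing $x$. So $\mathrm{Ent}(\mathcal C_x)\le C(1+\mathbb E|\mathcal C_x|)$, and $\mathrm{Ent}(Y')\le C|\partial B|$.

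Consider the configurations on $B$ that have the recorded boundary states, are magnetic on $\mathcal C$ and transverse on its $*$-neighbors, are transverse at all other sites $*$-adjacent to $B^c$, and whose remaining magnetic components fit in $k$. Any of them can be substituted into $\sigma^{0k}$ without leaving $\Omega_{0k}$ or changing the energy outside $E(B)$. Thus $\sigma^{0k}$ maximizes $W_B$ among them, and $(Y,Y',\xi_{E(B)})$ determines $\tau_B$ almost surely. By (4),

$$\mathrm{Ent}(Y|\xi_{E(B)})\ge0.14\,|\partial B|\log q .$$

Apply Lemma 1 conditionally on the variables of $\xi_{E(B)}$ other than $K_F$. Take $f(y)$ to be the maximum of $W_B$ over configurations in $\Omega_{0k}$ with orbitals $y$ on $F$. We obtain $\mathbb E[\max f-f(Y)]\ge cu|\partial B|$. Finally, $f(Y)\ge W_B(\sigma^{0k})$, whose mean is $e_{0k}|E(B)|/3$. ∎

Let $\Phi^{\pm k}_R$ be the maximum of $W_R$ over configurations $(\pm,k)$-adapted to $R$. Define $\Phi^{0k}_R$ in the same way, adding the terms $K_b$ on $\partial R$ with orbital $0$ at the outer ends. Put $Z_R=\Phi^{ik}_R-\mathbb E[\Phi^{ik}_R|\xi_{E(R)}]$, which vanishes for $i=\pm$.

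**Lemma 3.** *There is $\kappa=c\Lambda\le e/12$ with the following property. If $k'\le k$ and $(i,k')$ is good, then*

$$\Phi^{ik}_R\le\mathbb E[M_{ik}|\xi_{E(R)}]-e_{ik'}|R^c|+\gamma_i|\partial R|+Z_R,$$

*where*

$$\gamma_0=\frac e6-4\kappa,\qquad\gamma_\pm=-\frac e6+\frac{a_{\pm k'}}6+\frac\kappa8 .$$

*Proof.* We extend an optimizer on $R$ to an element of $\Omega_{ik}$.

For $i=\pm$, fill $R^c$ with $\sigma^{ik'}$ computed from tables equal to $\xi$ on $E(R^c)$ and resampled elsewhere. The tables on $\partial R$ are independent of both halves, so each bond there contributes at least $\mu(1-2\varepsilon)$ on average. Therefore

$$\mathbb E[M_{ik}|\xi_{E(R)}]\ge\Phi^{ik}_R+e_{ik'}\big(|R^c|-\tfrac16|\partial R|\big)+\mu(1-2\varepsilon)|\partial R| .$$

By (3), this gives the claimed bound with surface coefficient $-e_{ik'}/6+C\sqrt\varepsilon\,\Lambda$.

For $i=0$, split $R^c$ into the set $B_0$ of its isolated sites and the rest $B$. On $B$ use a maximizer of $W_B$ over $\Omega_{0k'}$. On $B_0$ use transverse orbitals $y$ and signs $+$. Let $G(y)$ be the maximum, over adapted configurations on $R$, of $W_R$ plus the $K$ terms on $\partial R$. For each fixed $y$, these terms have the same law as those with outer orbital $0$. Hence $G(y)$ and $\Phi^{0k}_R$ have the same mean given $\xi_{E(R)}$.

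Choose one bond at each site of $B_0$. Take $y$ uniform and independent of the disorder, and let $Y$ be the orbitals on the chosen bonds in the optimizer of $G(y)$. Given the disorder, $Y$ has entropy at least $|B_0|\log q$. Lemma 1, applied conditionally on the other variables, shows that maximizing over $y$ raises the conditional mean of $G$ by at least $cu|B_0|$.

The $J$ terms on $\partial R$ have mean zero, because we have not used them, and the bias vanishes there. Since $|\partial R|=|\partial B|+6|B_0|$, Lemma 2 gives

$$\mathbb E[M_{0k}|\xi_{E(R)}]\ge\Phi^{0k}_R-Z_R+e_{0k'}\big(|R^c|-\tfrac16|\partial R|\big)+cu|\partial R| .$$

By (3), $a_{0k'}\ge\max(0,2\mu-Cu)$. So $a_{0k'}/6+cu\ge4\kappa$, where $\kappa/\Lambda$ is a small constant independent of $\varepsilon$, which we also choose so that $\kappa\le e/12$. Finally take $\varepsilon$ small enough that $C\sqrt\varepsilon\,\Lambda\le\kappa/8$. ∎

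***Fluctuations and contours —*** For a pair $(i,k)$, set

$$X_R=\mathbb E[M_{ik}|\xi_{E(R)}]-\mathbb EM_{ik},\qquad X'_R=\mathbb E[M_{ik}|\xi_{E(R^c)}]-M_{ik}.$$

An *$(x,n)$-skeleton* is a $*$-connected set of at most $n$ sites containing $x$. It *covers* a bond if it contains both ends. Given $t>0$, call $(x,n)$ *bad* for $(i,k)$ if some $(x,n)$-skeleton has one of two properties:

- The sum of $|J_b(0,0)|+|K_b(0,0)|$ over its covered bonds exceeds $tn$.
- It covers $\partial R$ for a set with $|R|\le n^{3/2}$, and one of $|X_R|,|X'_R|,|Z_R|,|Z_{R^c}|$ exceeds $tn$.

**Lemma 4.** *For $t\ge C$, the probability that $(x,n)$ is bad is at most $\exp(-ct^2n^{1/3})$.*

*Proof.* There are at most $e^{Cn}$ skeletons and sets $R$. Gaussian concentration and a union bound handle the first property. They also handle $Z$, which, given the interior tables, is a centered $\sqrt{3n}$-Lipschitz function of the boundary tables.

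As a function of the tables on a bond set $F$, the maximum $M_{ik}$ is $\sqrt{2|F|}$-Lipschitz. Compare $X_R$ and $X_{R'}$ with the conditional expectation given $\xi_{E(R)\cap E(R')}$. Gaussian concentration yields

$$\mathbb P(|X_R-X_{R'}|>v)\le2\exp(-cv^2/|R\triangle R'|). \tag{5}$$

The same holds for $X'$, and $X_\emptyset=X'_\emptyset=0$.

Let $j_*$ be the largest $j$ with $2^j\le\min(\sqrt n,L/3)$. For $j\le j_*$, cut $T$ into a grid of boxes with sides in $[2^j,2^{j+1})$. Let $R^{(j)}$ be the union of the boxes more than half filled by $R$, and put $R^{(j_*+1)}=\emptyset$. Then $R^{(0)}=R$. Isoperimetry in a box gives $|R\triangle R^{(j)}|\le C2^jn$. Since $|R|\le\min(n^{3/2},N)$, it follows that

$$|R^{(j)}\triangle R^{(j+1)}|\le C2^jn\qquad(j\le j_*).$$

Two adjacent boxes, exactly one of which lies in $R^{(j)}$, contain at least $c4^j$ bonds of $\partial R$. There are thus at most $p=Cn4^{-j}$ such pairs, and they determine $R^{(j)}$ up to complement. List them along a walk of length $2n$ that starts at $x$ and visits the whole skeleton. In box units, their successive displacements have total length at most $C2^jp$. So $R^{(j)}$ takes at most $\exp(Cn(j+1)4^{-j})$ values.

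Apply (5) at step $j$ with $v=tn/[2(j+1)^2]$. The total failure probability is at most

$$\sum_{j\le j_*}2\exp\big(Cn(j+1)4^{-j}-ct^2n2^{-j}(j+1)^{-4}\big).$$

Since $2^j\le\sqrt n$, this gives the claim. ∎

We can now state the Peierls inequality. Partition $T$ into $O,R_+,R_0,R_-$, and put $U=O^c$. Let $\mathcal E$ be the set of bonds joining different parts. Assume:

1. $\sigma$ is $(j,k_j)$-adapted to $R_j$, and each $(j,k_j)$ is good.
2. Every bond of $\mathcal E$ joins different labels.
3. If $O\ne\emptyset$, then $\sigma$ is $(i,k)$-adapted to $O$, and some good pair $(i,k')$ with $k'\le k$ satisfies $a_{ik'}\le\delta\Lambda$ and $a_{ik'}|U|\le\kappa|\mathcal E|$.

Call $j$ *penalized* if $a_{jk_j}>\delta\Lambda/(k_j+1)$. The *weight* of the partition is

$$\omega=|\mathcal E|+\sum_{j\text{ penalized}}\frac{|R_j|}{k_j+1}.$$

**Lemma 5.** *Suppose an $(x,n)$-skeleton covers $\mathcal E$, $|U|\le n^{3/2}$, and $(x,n)$ is not bad for any of the pairs $(i,k)$ and $(j,k_j)$. Then*

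$$W(\sigma)\le M_{ik}-\delta\Lambda\omega+7tn. \tag{6}$$

*If $O=\emptyset$, the same holds with $eN$ in place of $M_{ik}$. In that case, if $\mathcal E$ contains $n_s\le|\mathcal E|/2$ bonds with labels $+-$, we may subtract a further $2\mu n_s$.*

*Proof.* Add the bounds of Lemma 3 for the four parts. This accounts for every bond except the $+-$ bonds of $\mathcal E$, each of which contributes $-\mu+K_b(0,0)-J_b(0,0)$. The volume terms $e|R_j|$ cancel $-e|U|$. The fluctuating terms total at most $7tn$.

Let $g_j=\delta\Lambda/(k_j+1)$ for penalized $j$, and $g_j=0$ otherwise. Then $a_{jk_j}\ge g_j$. Since $|R_j|\ge|\partial R_j|/6$,

$$-a_{jk_j}\big(|R_j|-\tfrac16|\partial R_j|\big)\le-g_j|R_j|+\tfrac16\delta\Lambda|\partial R_j| .$$

Take $\delta\Lambda\le\kappa/2$. Every magnetic part then has surface coefficient at most $-e/6+\kappa/4$. A $0\pm$ bond of $\mathcal E$ contributes at most $-3\kappa$. A $+-$ bond contributes at most

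$$-e/3+\kappa/2-\mu\le\min(-3\kappa,\,-2\mu+\kappa/2).$$

Summing, and using $a_{ik'}|U|\le\kappa|\mathcal E|$, proves all the claims. ∎

Our partitions come from contours. A *contour* is a connected component of the union of the closed dual squares that separate different labels. It is *small* if it lies in a dual cube of side $r$. We use two standard facts. A small contour $\Gamma$ encloses a set of sites $V(\Gamma)$ whose outer $*$-neighbors share one label, its *exterior label*. The interiors of two small contours are either nested, or disjoint and not $*$-adjacent.

Given the numbers $k_j$, a small contour with exterior label $j$ is *light* if $V(\Gamma)$ fits in $k_j$, and *heavy* otherwise. We may designate some contours as *roots*, provided every contour enclosing a root is a root. Within $U$, *erase* each outermost light non-root contour by giving its interior the exterior label. Let $R_j$ be the set of sites of $U$ with new label $j$. Then $\sigma$ is $(j,k_j)$-adapted to $R_j$, and $\mathcal E$ consists of the bonds of the surviving contours.

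In every application below, the exterior label of a heavy contour is penalized. This has the following consequence.

**Joining rule.** *The set $\mathcal E$ is covered by a set of at most $C\omega$ sites, each $*$-component of which covers a root or has at least $r$ sites.*

*Proof.* For each penalized $j$, take a grid of lines parallel to the first axis, with transverse gaps at most $k_j+1$. By averaging over translates, we may arrange that it contains at most $4|R_j|/(k_j+1)^2$ sites of $R_j$.

For each heavy contour $\Gamma$ with exterior label $j$, start just to the right of a rightmost site of $V(\Gamma)$. Walk transversally to the nearest grid line, then follow it to the right. Stop when the walk is about to leave $R_j$ or closes up. The transverse part has at most $2(k_j+1)$ steps, while $\Gamma$ has more than $k_j$ bonds. These walks and the endpoints of $\mathcal E$ therefore contain at most $C\omega$ sites.

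A component with fewer than $r$ sites lifts to $\mathbb Z^3$, and its contours are small. Its rightmost contour must be a root. Otherwise that contour is heavy, and its walk ends on a contour extending further right. ∎

A component with at least $r$ sites can be joined to any site while multiplying its size by at most a constant. All the skeletons below will have at most $n=\lceil C_1\omega\rceil$ sites, for one large universal $C_1$. We fix

$$t=\frac{\delta\Lambda}{60C_1},\qquad\text{so that}\qquad tn\le\frac{\delta\Lambda\omega}{30}. \tag{7}$$

Note that $t\to\infty$ as $q\to\infty$, uniformly in $\mu$.

***Ferromagnetic ordering —*** Call the label $j$ *stable* if $a_{jk}\le\delta\Lambda/(k+1)$ for all $k\le r$, and then set $r_j=r$. Otherwise let $r_j$ be the first $k$ at which the inequality fails. These notions depend on $\mu$ and $L$. By symmetry they agree for $+$ and $-$.

**Lemma 6.** *Every pair $(i,k)$ with $k\le r_i$ is good.*

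*Proof.* We induct on $k$, for all labels together. Let $1\le k\le r_i$, and suppose $\ell_x\ne i$ in $\sigma^{ik}$. Take the outermost contour $\Gamma$ around $x$ as the only root. Put $U=V(\Gamma)$, $k'=k-1$ and $k_j=\min(k-1,r_j)$.

The interiors of contours inside $\Gamma$ fit in $k-1$. A heavy one therefore has $k_j=r_j<k-1$, so its exterior label is penalized. Moreover $|U|\le k|\partial U|$ and $a_{ik'}\le\delta\Lambda/k$, which gives assumption 3.

The joining rule, with one more path from $x$ to $\Gamma$, provides an $(x,n)$-skeleton. Isoperimetry gives $|\mathcal C_x|\le|U|\le n^{3/2}$. Since $W(\sigma^{ik})=M_{ik}$, (6) and (7) force $(x,n)$ to be bad for one of four pairs. Hence, for large $q$,

$$\mathbb E|\mathcal C_x|\le4\sum_{n\ge1}n^{3/2}e^{-ct^2n^{1/3}}\le\varepsilon.\qquad∎$$

Let $\mathcal G$ be the event that $|M-eN|\le L^{7/4}$ and that no $(x,n)$ with $n\ge(\log L)^4$ is bad for any $(j,r_j)$. By Lemma 4 and Gaussian concentration, $\mathbb P(\mathcal G^c)$ decays faster than any power of $L$.

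The *canonical partition* of a configuration $\sigma$ is the one with $U=T$, no roots and $k_j=r_j$. Its penalized labels are the unstable ones. Let $\omega(\sigma)$ be its weight.

**Lemma 7.** *Either $\omega(\sigma)\ge cL^2$, or some stable label $i$ has $|R_i|>N/2$. On $\mathcal G$, for large $L$, every $\sigma$ satisfies*

$$M-W(\sigma)\ge\delta\Lambda\,\omega(\sigma)/4 .$$

*Proof.* Suppose no stable label has $|R_i|>N/2$. The largest part has at least $N/3$ sites. If its label is unstable, its volume term in $\omega$ is at least $cL^2$. If its label is stable, isoperimetry gives $|\mathcal E|\ge cL^2$. In both cases $n\ge L^2$, and Lemma 5 with $O=\emptyset$ gives $M-W(\sigma)\ge\delta\Lambda\omega/2-L^{7/4}$.

Otherwise take the large stable part as $O$, with $k=k'=r$. Isoperimetry gives $|U|\le C\min(L|\partial U|,|\partial U|^{3/2})$, so assumption 3 holds for small $\delta$. If $\omega>0$, the joining rule without roots shows that $n\ge r$. Now apply (6) and $M_{ir}\le M$. ∎

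On $\mathcal G$, every ground state therefore has weight zero. So *some label is stable, and every ground state belongs to $\Omega_{ir}$ for a stable $i$.*

By the usual subadditivity argument, $e$ converges to a convex function $e_\infty(\mu)$. Put $A(\sigma)=\sum_{xy}\ell_x\ell_y=\partial W/\partial\mu$. Suppose that along a sequence of sizes the pairs $(i,k)$ are good and $a_{ik}\to0$. Using $\sigma^{ik}$ as a trial state at other values of $\mu$ shows that every limit point of $\mathbb EA(\sigma^{ik})/N$ is a subgradient of $e_\infty$ at $\mu$. It is at most $3\varepsilon$ if $i=0$, and at least $3-12\varepsilon$ if $i=\pm$.

Since some label is always stable, each $\mu$ has a subgradient outside $(3\varepsilon,3-12\varepsilon)$. Hence $e_\infty(\mu)-3\mu/2$ has a unique minimizer $\mu_F$ on $[0,\infty)$. We set $\rho_F=\mu_F/(1+\mu_F)$.

If $r_i\to\infty$ along a subsequence, the preceding argument applies to $(i,r_i-1)$. Consequently:

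- For $\mu<\mu_F$, $r_\pm$ stays bounded, and $0$ is the only stable label for large $L$.
- For $\mu>\mu_F$, $r_0$ stays bounded, and $\pm$ are the only stable labels for large $L$.

In the second case (3) gives $cu\le3\mu+C\sqrt\varepsilon\,u$, so $\mu_F\ge cu$. Also $3\mu_F/2\le e_\infty(0)\le Cu$. Thus $\mu_F$ is of order $u$.

Above $\mu_F$, on $\mathcal G$, a uniform ground state is distributed as $\sigma^{+r}$ up to a global reversal. Lemma 6 gives $\liminf m\ge1-2\varepsilon$.

Below $\mu_F$, it is distributed as $\sigma^{0r}$. Reversing a magnetic component preserves the energy, so the mean square longitudinal magnetization is at most $\mathbb E|\mathcal C_x|/N+o(1)$. Transverse correlations between distinct sites have mean zero, because reversing the transverse states at one site can be absorbed into the signs of $J$. Hence $m\to0$.

***Sponges and system-size excitations —*** Let $\mu>\mu_F$ and work on $\mathcal G$. By symmetry we may assume that the ground state $\sigma$ lies in $\Omega_{+r}$. If $\omega(\sigma')\ge cL^2$, then (2) follows from Lemma 7. Otherwise reverse $\sigma'$ if necessary, so that its canonical partition has $|R_+|>N/2$, and let $B=R_+^c$.

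We must exclude a long chain of overlapping droplets of $\sigma$ and $\sigma'$. The *pieces* of $\sigma$ are the interiors of its outermost contours. The pieces of $\sigma'$ are $B$ and the interiors of its outermost light contours with exterior label $+$. The two configurations agree outside these pieces.

Keep $B$. Keep also those interiors that meet $D$ and are not contained in another piece, taking one copy when two pieces coincide. The kept pieces cover $D$. Let $U$ and $U'$ be their unions for $\sigma$ and for $\sigma'$.

Make the contours of the kept interiors roots, and erase inside them with $k_j=r_j$. In $B$ retain the canonical partition. We obtain two partitions satisfying assumptions 1–3, with $i=+$ and $k=k'=r$. Let $\omega$ be the sum of their weights. By isoperimetry,

$$|D|\le|U|+|U'|\le C\omega^{3/2}. \tag{8}$$

The joining rule gives a skeleton for each nonempty kept piece. Since $D$ is connected, the kept pieces meeting $D$ form a connected graph under overlap or adjacency. Take a spanning tree of this graph, starting from $B$ if $B$ meets $D$.

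A child $V$ is $*$-connected and touches its parent without being contained in it. So it has a site within distance two of the parent's boundary, and the two skeletons can be joined using $C|\partial V|$ sites. If $B$ is nonempty and misses $D$, its skeleton has at least $r$ sites and can be joined as before.

Thus one skeleton with at most $n=\lceil C_1\omega\rceil$ sites serves both partitions. By (8), $n\ge|D|^{2/3}\ge(\log L)^4$. Add the two inequalities (6) and use $W(\sigma)=M$. This gives

$$M-W(\sigma')\ge\delta\Lambda\omega-14tn\ge\delta\Lambda\omega/2 ,$$

and (2) follows from (8).

If $\sigma'$ is a sponge, then both $\sigma'$ and its reversal differ from $\sigma$ on a connected set of at least $L$ sites. The bound on sponges follows.

***Domain walls —*** Let $M^{AP}$ be the maximum of the antiperiodic function $W^{AP}$, twisted in the first direction, so that $\Delta E=(1-\rho)(M-M^{AP})$. Reversing the spins in a slab moves the seam to any of the $L$ parallel planes of bonds $P$.

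Let $W^P$ be the periodic function in which $J_b(a,a')$ is negated for $b\in P$ and $a,a'\ge1$. It has the same law as $W$. Its maximum $M'$ does not depend on $P$, by a gauge transformation of the transverse spins. With the seam at $P$,

$$W^{AP}(\sigma)=W^P(\sigma)-2\sum_{b=xy\in P}\big(\mu+J_b(0,0)\big)\ell_x\ell_y. \tag{9}$$

With probability tending to one, $\mathcal G$ holds for $W$ and for every $W^P$, and all table entries are at most $\log L$ in absolute value. We assume this, and let $\sigma$ maximize $W^{AP}$.

First let $\mu>\mu_F$, and fix $\mu'\in(\mu_F,\mu)$. Since $W(\sigma)\ge M-o(N)$,

$$(\mu-\mu')A(\sigma)\ge M(\mu)-M(\mu')-o(N).$$

The slope of $e_\infty$ on $(\mu',\mu)$ is at least $3-12\varepsilon$. By concentration, $A(\sigma)\ge2.8N$ with high probability. Bonds in the other two directions contribute at most $2N$. We can therefore move the seam to a plane $P$ on which $n_s\ge0.7L^2$ bonds then have labels $+-$.

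Take $U=T$ and $k_j=r_j$, and let the roots be the contours meeting the dual plane of $P$. Add the endpoints of $P$ to the skeleton. Along the winding line through each of the $n_s$ bonds, the label after erasure must change again, so $|\mathcal E|\ge2n_s$. The last part of Lemma 5, applied to $W^P$, cancels the gain $2\mu n_s$ in (9). Hence

$$M^{AP}\le eN-\delta\Lambda\omega+9tn\le eN-\delta\Lambda L^2/2 .$$

Since $M\ge eN-L^{7/4}$, part (b) is proved.

Now let $\mu<\mu_F$. A magnetic $*$-component that fits in $r$ is insensitive to the twist, because we may reverse its spins on one side of the seam. The ground states of $W^P$ have only such components, so $M^{AP}\ge M'$.

Conversely, let $B_1$ be the union of the magnetic $*$-components of $\sigma$ that do not fit in $r$. Move the seam to a plane containing at most $|B_1|/L$ bonds of $E(B_1)$, and adjust the small components as above. In the canonical partition, $B_1\subset R_+\cup R_-$. By (9) and Lemma 7,

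$$M^{AP}\le M'-\frac{\delta\Lambda|B_1|}{4(r_++1)}+2(\mu+\log L)\frac{|B_1|}L .$$

Since $r_+$ is bounded, $M^{AP}=M'$ for large $L$.

We finish with the standard bound on twist fluctuations [15]. Given all variables except the negated ones, $M$ and $M'$ have the same mean. Each is $L$-Lipschitz in the negated variables. The Gaussian Poincaré inequality gives $\mathbb E(M-M')^2\le4L^2$, which proves (a). ∎

***Discussion and conclusions —*** For large $q$, the magnetization and the domain-wall tension of model (1) appear at exactly the same bias, and no bounded-energy sponge survives beyond it. This is the absence of coexistence proposed in [1], now in the limit $L\to\infty$ and with no undecided window.

The theorem does not reproduce every finding of [1]. Our transition is discontinuous, whereas the data for Ising spins indicate a continuous one [1,2]. We show that the glass has no domain-wall tension, but not that it breaks replica symmetry. We also do not treat positive temperature or the point $\rho=\rho_F$.

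The entropy argument behind (4) uses only independent bonds and lattice symmetry, so it applies to Ising spins as well. Large $q$ is needed to turn it into a tension, of order $\sqrt{\log q}$, that dominates the fluctuations of Lemma 4. Reaching $q=0$ will require a different way to control those fluctuations.
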